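# Blow-up for incompressible active scalars throughout the supercritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\partial_t\theta+u\cdot\nabla\theta+\nu(-\Delta)^{\gamma/2}\theta=f$, where the divergence-free velocity $u$ is obtained from $\theta$ by a multiplier of order zero that is not odd. The incompressible porous media equation is the main example. For every $\gamma<1$ and every dimension $d\ge2$, we construct a solution that starts from smooth data and becomes singular in finite time. The force is smooth in space and time, up to and including the singular time. The Hölder exponent of the singularity can be any number in $(0,1-\gamma)$. Thus both the critical exponent $\gamma=1$ for global regularity and the exponent $1-\gamma$ in Silvestre's regularity criterion are sharp for each of these equations.

## 1. Introduction

Let $d\ge2$, let $\mathbb X$ be $\mathbb R^d$ or $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and let $\Lambda=(-\Delta)^{1/2}$. We study

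$$\mathcal N(\theta):=\partial_t\theta+T\theta\cdot\nabla\theta+\nu\Lambda^\gamma\theta=f,\qquad T=m(-i\nabla).\tag{1}$$

The symbol $m\in C^\infty(\mathbb R^d\setminus\{0\};\mathbb C^d)$ is positively homogeneous of degree zero, and

$$m(-\xi)=\overline{m(\xi)},\qquad \xi\cdot m(\xi)=0,\qquad m(0):=0 .$$

Thus $u=T\theta$ is real and divergence free. The symbol is *not odd* exactly when $\operatorname{Re}m\not\equiv0$. This is the class for which Isett and Vicol [IV] constructed non-unique Hölder solutions. It contains the incompressible porous media equation (IPM), for which $m(\xi)=\xi_d\,\xi/|\xi|^2-e_d$.

### Previous results

**Regularity.** For $\nu>0$ and $\gamma=1$, smooth solutions are global. This is due to Caffarelli and Vasseur [CV] and, for the surface quasi-geostrophic equation (SQG), independently to Kiselev, Nazarov and Volberg [KNV]. See also [KN], and [CCGO] for IPM. Logarithmically weaker dissipation is treated in [DKSV].

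For $0<\gamma<1$, Silvestre's differentiability theorem [S] implies that a solution bounded in $C^\beta$ with $\beta>1-\gamma$ stays smooth. For SQG this criterion is due to Constantin and Wu [CW]. The basic question left by this theory is whether incompressibility prevents singularities when $\gamma<1$.

**Singularities with dissipation.** Blow-up is known for compressible models, such as Burgers' equation with $\gamma<1$ [KNS] and the Córdoba–Córdoba–Fontelos equation with $\gamma<1/2$ [LR]. Loss of continuity is known for the linear equation with a prescribed rough divergence-free drift [SVZ]. There are also singular IPM solutions of infinite energy [CCGO].

**Singularities for inviscid IPM.** For $d=2$ and $\nu=0$, Córdoba and Martínez-Zoroa [CM] proved blow-up with a force smooth in space. Alpöge, Buckmaster and Coiculescu [ABC] made the force smooth in space and time. The preprints of Zheng [Z] and Dai [D] remove the force. The solutions in [ABC, Z] stay bounded in every $C^\beta$, $\beta<1$. By [S], no such singularity can occur when $\nu,\gamma>0$. Forced blow-up results for other fluid equations include [CDLM, CMZ, O].

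To our knowledge, blow-up of smooth finite-energy solutions with a smooth force was not known for any equation (1) with $\nu,\gamma>0$.

### Main result

Write $H^\infty=\bigcap_kH^k(\mathbb X)$.

**Theorem 1.** *Suppose $m$ is not odd. Let $\nu\ge0$, $0\le\gamma<1$ and $0<\beta<1-\gamma$. There are a force $f\in C^\infty([-1,0];H^\infty)$ and a solution $\theta\in C^\infty([-1,0);H^\infty)$ of (1), with $\theta(-1)=0$, such that*

$$\sup_{t<0}\|\theta(t)\|_{C^\beta}<\infty,\qquad \lim_{t\uparrow0}\|\theta(t)\|_{C^{\beta'}}=\infty\quad\text{for every }\beta'\in(\beta,1).$$

*In particular $\|\nabla\theta(t)\|_{L^\infty}\to\infty$.*

*On $\mathbb T^d$, given $k\in\mathbb N$ and $\varepsilon_0>0$, one can also arrange the following. At some time $t_0<0$ the solution is a trigonometric polynomial in one variable $\ell\cdot x$, and $\|f\|_{C^k([t_0,0]\times\mathbb T^d)}\le\varepsilon_0$.*

The force extends smoothly past $t=0$. Smooth solutions are unique by the $L^2$ energy estimate, so the Cauchy problem with these data has no global smooth solution.

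**Corollary 2.** *Let $m$ be not odd, $\nu>0$, $0<\gamma\le1$ and $\mathbb X=\mathbb T^d$.*

1. *Equation (1) is globally regular for all smooth data and forces if and only if $\gamma=1$.*
2. *A bound in $L^\infty_tC^\beta_x$ excludes blow-up if $\beta>1-\gamma$, and does not if $\beta<1-\gamma$.*

*Proof.* The negative statements follow from Theorem 1. The positive ones are known, and we recall why a force does not affect them.

By [S, Theorem 1.1], a bounded solution with drift and force in $L^\infty_tC^{1-\gamma+\alpha}_x$, $0<\alpha<\gamma$, is bounded in $C^{1,\alpha}$ away from the initial time. Since $T$ preserves Hölder spaces, this and the usual $H^k$ estimate give continuation when $\beta>1-\gamma$.

For $\gamma=1$, the maximum principle bounds $u$ in $L^\infty_t\mathrm{BMO}$. The linear evolution with such a divergence-free drift maps smooth data boundedly into some $C^\alpha$ [CV, KN]. Duhamel's formula then bounds $\theta$ in $C^\alpha$, and the previous paragraph applies. ∎

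Theorem 1 applies to $u=R^\perp\theta+\varepsilon R^\perp R_1\theta$ for every $\varepsilon\ne0$, where $R$ is the vector of Riesz transforms. So a proof of global regularity for supercritical SQG that tolerates smooth forces cannot be stable under perturbations of the multiplier. We do not treat odd symbols, and hence not SQG itself. Nor do we treat $f=0$ or the endpoint $\beta=1-\gamma$.

### The method

We use the layer cascade of [CM]. A background gradient of size $G$ amplifies a short wave at rate $G$, and that wave becomes the next background. To beat the dissipation, the new frequency $N$ must satisfy $N^\gamma\ll G$. Successive frequencies are therefore related by a power $b$, which is close to $1$ when $\gamma$ is close to $1$.

In this regime the non-oscillating field generated by a wave is far too large to be absorbed into a smooth force, as it is in [ABC]. It must be solved for. But it is nonlocal, it can excite every instability of the background, and it can shift the phase of the wave by many periods. We deal with this in three ways.

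- Each wave is amplified in a nearly most unstable direction. Its quadratic errors then grow faster than any free solution of the linearized equation, as in Grenier's scheme [G]. An auxiliary *steering wave* turns it, at the last moment, into the direction needed for the next stage.
- The waves have a sawtooth profile. A weighted energy of Rayleigh–Arnold type then shows that the background has no instability much faster than the one we use. This holds however large the odd part of $m$ is.
- The phase is one of the unknowns, as in strong nonlinear geometric optics [Ch].

Asymmetric profiles and equations for the mean field also appear in [Z], with different estimates. Smoothing between stages to avoid a loss of derivatives follows [ABC].

## 2. Preliminaries

Dot products are bilinear. We write $(\nabla u)_{ik}=\partial_ku_i$ and $(a\otimes b)_{ik}=a_ib_k$. Multiplying $m$ by a positive constant only rescales $\theta$ and $f$.

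### 2.1. Two directions and two models

**Lemma 3.** *After multiplying $m$ by a positive constant, there are unit vectors $n,p$ such that*

$$\operatorname{Re}m(n)=0,\qquad \operatorname{Re}m(p)\cdot n=-1,\qquad |\operatorname{Re}m(\xi)\cdot n|\le1\quad\text{for all }\xi .$$

*Proof.* Let $W\neq\{0\}$ be the span of the values of $\operatorname{Re}m$. On the unit sphere of $W$, the field $\operatorname{Re}m$ is even and tangent. We claim that it has a zero $n$ there.

This is clear if $\dim W=1$. Otherwise, a nowhere vanishing tangent field gives, after normalization, a self-map of the sphere homotopic to the identity. But an even map has even degree, because the preimages of a regular value come in antipodal pairs. This proves the claim.

Since $n\in W$, the function $\operatorname{Re}m\cdot n$ is not identically zero. Let $p$ maximize its absolute value. Normalize $m$, and replace $n$ by $-n$ if necessary. ∎

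Note that $p\neq\pm n$. Put $\varpi=-m(p)\cdot n$, so that $\operatorname{Re}\varpi=1$. Since $\operatorname{Re}m$ is even and continuous, we can fix a large $c_*>0$ with

$$\mu_*:=-\operatorname{Re}m(n-c_*p)\cdot n\in[\tfrac34,1].$$

For $s\le0$ we define two models. Each consists of a scalar gradient $g_*$, a velocity gradient $\Sigma_*$, a wave vector $\xi_*$ and a growth rate $\mu$.

- **Model I:** $g_*=n$, $\ \Sigma_*=0$, $\ \xi_*=p$, $\ \mu=1$.
- **Model II:** $g_*=n+c_*\operatorname{Re}(e^{\varpi s})\,p$, $\ \Sigma_*=c_*\operatorname{Re}\big(e^{\varpi s}m(p)\big)\otimes p$, $\ \xi_*=g_*-c_*p$, $\ \mu=\mu_*$.

In both models,

$$\dot\xi_*=-\Sigma_*^{\mathsf T}\xi_*,\qquad C^{-1}\le|\xi_*|\le C,\qquad |\Sigma_*|+|\operatorname{Re}m(\xi_*)\cdot g_*+\mu|\le Ce^s.\tag{2}$$

For Model II, the first identity follows from $m(p)\cdot\xi_*=m(p)\cdot n=-\varpi$. The other two statements hold because $\xi_*\in n+\mathbb Rp$ and $|\xi_*-(n-c_*p)|\le c_*e^s$.

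Define

$$A_*(s)=\exp\int_s^0m(\xi_*)\cdot g_*\,ds',\qquad\text{so that}\quad |A_*(s)|\le Ce^{\mu s}.$$

In Model I, $A_*=e^{\varpi s}$. In Model II, $\xi_*(0)=n$. Model II is the background produced by the wave of Model I.

### 2.2. The profile

**Lemma 4.** *There is an integer $J\geq 1$ with the following property. Put $\kappa=1/J$. On $\mathbb R^d$ or any flat torus, if $-\kappa\le h\le1$ and $z\in L^2$ is real, then*

$$-\int\frac{h\,z\,(n\cdot Tz)}{h+2\kappa}\le\frac98\int\frac{z^2}{h+2\kappa}.$$

*Proof.* Let $\mathcal E^2=\int z^2/(h+2\kappa)$. Then $\|z\|_2^2\le(1+2\kappa)\mathcal E^2$ and $\|z/(h+2\kappa)\|_2^2\le\mathcal E^2/\kappa$. By Plancherel and Lemma 3, $-\int z\,(n\cdot Tz)\le\|z\|_2^2$. Since $h/(h+2\kappa)=1-2\kappa/(h+2\kappa)$, the left side is at most

$$\Big(1+2\kappa+2\|m\|_\infty\sqrt{\kappa(1+2\kappa)}\Big)\mathcal E^2 .$$

Take $\kappa$ small. ∎

Fix this $J$, and set

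$$P(\vartheta)=\sum_{j=1}^Jc_je^{ij\vartheta},\qquad c_j=\frac2J\Big(1-\frac j{J+1}\Big).$$

The $c_j$ sum to $1$, and $1+J\operatorname{Re}P$ is the Fejér kernel. Hence

$$P(0)=1,\qquad|P|\le1,\qquad\operatorname{Re}P\ge-\kappa .$$

We call a smooth complex function $H$ of time and space *admissible* if $H(0,0)=1$, $|H|\le1$ and $\operatorname{Re}H\ge-\kappa$.

### 2.3. Parameters

Fix $b\in(1,2]$ with $b\gamma<1-\beta$, and put $E=4/(b-1)$. Fix $\delta>0$ so small that $\sigma=(1-\beta)(1-\delta/b)$ satisfies

$$\sigma-b\gamma\ge\delta,\qquad(1-\sigma)(b-1)\ge5\delta,\qquad\sigma(b-1)\ge\delta.\tag{3}$$

In particular $b-1\ge6\delta$. For a large parameter $L$, put

$$\epsilon=L^{-\delta},\qquad K=(\log L)^2,\qquad G=L^\sigma .$$

**Conventions.** The construction has an accuracy parameter $M$, and $L$ is always large depending on $M$.

- We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\le C'K^{C'}Y$ with $C'$ independent of $L$. The constant $C'$ may depend on $M$ and on the number of derivatives involved.
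- Constants written $C$ or $c$ are independent of both $L$ and $M$.
- A quantity is *negligible* if it is $\tilde O(L^{-Q})$ for every $Q$.

The domain $\mathbb Y$ is $\mathbb R^d$ or a cubic torus of period at least $L$. Sobolev inequalities hold uniformly on these domains.

### 2.4. Multipliers acting on oscillations

We need the standard expansion, with uniform constants.

**Lemma 5.** *Let $q$ be smooth away from $0$ and positively homogeneous of degree $\alpha\in[0,1]$. Let $a$ be supported in a ball of radius $C$ in $\mathbb Y$, and let $\Phi$ be real. Suppose that $|\nabla^ka|+|\nabla^{k+1}\Phi|\lesssim1$ for all $k\ge0$, and that $C^{-1}\le|\nabla\Phi|\le C$ on $\operatorname{supp}a$. Then, for real $|\omega|\ge1$ and each integer $R\ge1$,*

$$\big\|q(-i\nabla)(ae^{i\omega\Phi})-e^{i\omega\Phi}q^\Phi_\omega a\big\|_{L^2\cap L^\infty}\lesssim|\omega|^{\alpha-R},$$

*where*

$$q_\omega^\Phi a=q(\omega\nabla\Phi)a+\sum_{k=1}^{R-1}|\omega|^{\alpha-k}\mathcal Q_k^\pm a,\qquad \pm=\operatorname{sgn}\omega .$$

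*The $\mathcal Q_k^\pm$ are differential operators. Their coefficients are polynomials in the derivatives of $\Phi$ and in the derivatives of $q$ at $\pm\nabla\Phi$.*

*Proof.* Replacing $\Phi$ by $-\Phi$, assume $\omega>0$. Take an even $\rho\in C_c^\infty(\mathbb R^d\setminus\{0\})$ equal to $1$ near the annulus $C^{-1}\le|\xi|\le C$.

Where $\rho(\xi/\omega)\ne1$, we have $|\omega\nabla\Phi-\xi|\ge c(\omega+|\xi|)$ on $\operatorname{supp}a$. Integration by parts shows that the Fourier transform of $ae^{i\omega\Phi}$ is $\tilde O((\omega+|\xi|)^{-Q})$ there, for every $Q$. So we may replace $q(\xi)$ by $q(\xi)\rho(\xi/\omega)$.

Let $\mathcal K$ be the Schwartz function with $\hat{\mathcal K}=q\rho$. The remaining expression is

$$\omega^\alpha e^{i\omega\Phi(y)}\int_{\mathbb R^d}\mathcal K(x)e^{-ix\cdot\nabla\Phi(y)}F(1/\omega,y,x)\,dx,$$

where

$$F(h,y,x)=a(y-hx)\exp\Big(ih\int_0^1(1-\tau)\nabla^2\Phi(y-\tau hx)[x,x]\,d\tau\Big).$$

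Expand $F$ in $h$ at $0$. The Taylor coefficients are polynomials in $x$, and integrating them gives the stated terms. For $0\le h\le1$,

$$|\partial_h^RF|\lesssim(1+|x|)^{3R}\sum_{k\le R}|\nabla^ka(y-hx)|.$$

Minkowski's inequality now bounds the remainder. ∎

If $q(-\xi)=\overline{q(\xi)}$, the construction gives $q^\Phi_{-\omega}\bar a=\overline{q^\Phi_\omega a}$.

## 3. One wave, to arbitrary accuracy

Let $U$ and $g$ be smooth real vector fields on $[-K,0]\times\mathbb Y$, with $\operatorname{div}U=0$. They represent the velocity and the scalar gradient of a background. Write $D=\partial_s+U\cdot\nabla$, and let $Y(s)$ be the trajectory of $U$ with $Y(0)=0$. Fix one of the two models and assume the following.

**(A1)** For some $\Omega\ge1$, which may depend on $L$, and all $k,l\ge0$,

$$|\partial_s^l\nabla^k(g,\nabla U)|\lesssim\Omega^l,\qquad|\partial_s^lU|\lesssim\Omega^{l+1},\qquad|\nabla g|+|\nabla^2U|\lesssim\epsilon .$$

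**(A2)** There are a smooth function $h$ with $-\kappa\le h\le1$ and $|Dh|\lesssim\epsilon^{1/4}$, and a field $v\perp n$ with $|v|\le C$, such that everywhere

$$|g-hn|+|\nabla U-v\otimes n|\le Ce^s+\tilde O(\epsilon^{1/4}).$$

**(A3)** At the points $(s,Y(s))$ we have $(g,\nabla U)=(g_*,\Sigma_*)+\tilde O(\epsilon^{1/4})$.

**Proposition 6.** *Assume (A1)–(A3), and let*

$$0<\eta\le C\epsilon,\qquad\epsilon^{-1}\le\lambda\le L,\qquad0\le\tilde\nu\lambda^\gamma\le C\epsilon .$$

*For every $M$, and $L$ large, there are a real $w\in C^\infty([-K,0];H^\infty(\mathbb Y))$, vanishing near $s=-K$, and an admissible $H$, such that for all $s\in[-K,0]$*

$$\|Dw+Tw\cdot g+Tw\cdot\nabla w+\tilde\nu\Lambda^\gamma w\|_{L^2}\le L^{-M},\tag{4}$$

$$|w|\le C\eta,\qquad\|\partial_s^l\nabla^k(w,Tw)\|_{L^2\cap L^\infty}\lesssim\eta\lambda^k(\lambda\Omega)^l\quad(k,l\ge0),\tag{5}$$

$$|\nabla H|\le C\lambda,\qquad|(D+Tw\cdot\nabla)H|\lesssim\epsilon,\tag{6}$$

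$$\Big|\frac{\nabla w}{\eta\lambda}-\operatorname{Re}(A_*H)\,\xi_*\Big|+\Big|\frac{\nabla Tw}{\eta\lambda}-\operatorname{Re}\big(A_*H\,m(\xi_*)\big)\otimes\xi_*\Big|\lesssim\epsilon+|s|\epsilon^{1/4}.\tag{7}$$

No smallness of $\eta\lambda$ or of $\eta^2\lambda$ is assumed. This is what allows $\gamma$ to be close to $1$.

*Proof.*

**Step 1. Leading phase and amplitude.** Let $\mathcal T_r$ be the union of the trajectories of $U$ that end in $\{|y|\le r\}$ at $s=0$. By (A1) and (A3),

$$(g,\nabla U)=(g_*,\Sigma_*)+\tilde O(\epsilon^{1/4})\qquad\text{for }|y-Y(s)|\le K.\tag{8}$$

In this region $|\nabla U|\le Ce^s+\tilde O(\epsilon^{1/4})$, and the integral of this bound over $[-K,0]$ is at most $C$. By Gronwall's inequality and continuity, $|y-Y(s)|\le C$ on $\mathcal T_3$. So (8) holds on $\mathcal T_3$.

Define $\chi$ and $\phi$ by $D\chi=D\phi=0$, with fixed smooth data at $s=0$:

- $\chi(0,\cdot)$ is supported in the unit ball, takes values in $[0,1]$, and equals $1$ at the origin;
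- $\phi(0,\cdot)$ is supported in $\{|y|<3\}$ and equals $\xi_*(0)\cdot y$ on $\{|y|\le2\}$.

From $D\nabla\phi=-(\nabla U)^{\mathsf T}\nabla\phi$, (2) and (8), we get

$$\nabla\phi=\xi_*+\tilde O(|s|\epsilon^{1/4})\quad\text{on }\mathcal T_2.\tag{9}$$

On $\mathcal T_2$ put $\Gamma=-m(\nabla\phi)\cdot g$. Then $\Gamma=-m(\xi_*)\cdot g_*+\tilde O(\epsilon^{1/4})$, so

$$|\operatorname{Re}\Gamma-\mu|\le Ce^s+\tilde O(\epsilon^{1/4}).\tag{10}$$

Let $A$ solve $DA=\Gamma A$ with $A(0,\cdot)=\chi(0,\cdot)$. It is supported in $\mathcal T_1$, and

$$A=\chi A_*\big(1+\tilde O(|s|\epsilon^{1/4})\big).\tag{11}$$

**Step 2. Linear estimates.** Write $F\in\mathcal O_\alpha(\rho)$ if

$$\|\partial_s^lF(s)\|_{H^k}\lesssim\rho\,\Omega^le^{\alpha s}\qquad\text{for all }k,l\ge0,\ s\in[-K,0].$$

We claim that $\chi,\phi\in\mathcal O_0(1)$ and $A\in\mathcal O_\mu(1)$. We also claim the following for solutions with zero data at $s=-K$.

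- **(a)** If $F\in\mathcal O_\mu(\rho)$ is supported in $\mathcal T_1$, then the solution of $Da-\Gamma a=F$ has the same two properties. The same holds with $\bar\Gamma$ in place of $\Gamma$.
- **(b)** If $F\in\mathcal O_{2\mu}(\rho)$ is supported in $\mathcal T_3$, then the solution of $D\psi=F$ has the same two properties.
- **(c)** If $F\in\mathcal O_{2\mu}(\rho)$ is real, then the solution of $Dz+Tz\cdot g=F$ is in $\mathcal O_{2\mu}(\rho)$.

These are linear transport equations perturbed by operators bounded on every $H^k$, so smooth solutions exist. It suffices to prove the bounds for $l=0$. Time derivatives are then recovered inductively from the equations and (A1), starting with $\phi$. Each costs a factor $\Omega$ and one spatial derivative.

For (a), put $\tilde a=e^{-\mu s}a$. Differentiate the equation $k$ times. By (8) and (10), along trajectories in the tube,

$$\big|D|\nabla^k\tilde a|\big|\le\big(C_ke^s+\tilde O(\epsilon^{1/4})\big)|\nabla^k\tilde a|+\tilde O\Big(\sum_{k'<k}|\nabla^{k'}\tilde a|\Big)+e^{-\mu s}|\nabla^kF|.$$

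The imaginary part of $\Gamma$ does not contribute to the first term. The coefficient of that term has bounded integral. So Gronwall's inequality and induction on $k$ lose only powers of $K$, in either time direction. The sections of the tubes have bounded volume, so pointwise bounds give $H^k$ bounds.

The same computation with $\Gamma$ and $\mu$ replaced by $0$ proves (b) and the claims for $\chi$ and $\phi$. We apply it first, since it supplies the bounds on the derivatives of $\Gamma$ used above. We then obtain (a) and the claim for $A$.

For (c) there is no localization, and we use (A2). Take an orthonormal frame whose last vector is $n$. For a small constant $\varrho=\varrho(k)$, put

$$\tilde\nabla=(\partial_1,\dots,\partial_{d-1},\varrho\,\partial_n),\qquad\mathcal E_k^2=\int\frac{|\tilde\nabla^kz|^2}{h+2\kappa}.$$

Each component $Z$ of $\tilde\nabla^kz$ satisfies

$$DZ+h\,n\cdot TZ=-(g-hn)\cdot TZ-\mathcal C+\mathcal R .$$

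Here $\|\mathcal R\|_2\lesssim\|z\|_{H^{k-1}}+\|F\|_{H^k}$. The term $\mathcal C$ is a sum of $k$ terms $(\tilde\partial_iU\cdot\nabla)Z'$, where $Z'$ is a component of $\tilde\nabla^{k-1}z$. For $k=0$, both $\mathcal C$ and $\|z\|_{H^{k-1}}$ are absent.

The part $v\otimes n$ of $\nabla U$ contributes to $\mathcal C$ only when $i=d$. Since $v\perp n$, it contributes $\varrho\,v\cdot\tilde\nabla Z'$. Hence

$$\|\mathcal C\|_2\le C_k\Big(\varrho+\varrho^{-1}\big(e^s+\tilde O(\epsilon^{1/4})\big)\Big)\mathcal E_k .$$

Now use $\operatorname{div}U=0$, the bound on $Dh$, and Lemma 4. For $\varrho$ small enough,

$$\frac{d\mathcal E_k}{ds}\le\Big(\frac54+C_ke^s+\tilde O(\epsilon^{1/4})\Big)\mathcal E_k+\tilde O\big(\|z\|_{H^{k-1}}+\|F\|_{H^k}\big).$$

Since $2\mu\ge\frac32>\frac54$, Gronwall's inequality and induction on $k$ prove (c).

**Step 3. The modulation system.** We look for

$$w=z+\sum_{j\ne0}a_je^{ij\lambda\Phi},\qquad\Phi=\phi+\psi-\psi(0,0).\tag{12}$$

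The unknown is $V=(\psi,z,(a_j)_{j\ne0})$. The functions $\psi$ and $z$ are real, and $\psi$ is supported in $\mathcal T_3$. The $a_j=\overline{a_{-j}}$ are supported in $\mathcal T_1$ and vanish for $|j|$ above a bound independent of $L$. Write $V\in\mathcal O(\rho)$ if $\psi,z\in\mathcal O_{2\mu}(\rho)$ and all $a_j\in\mathcal O_\mu(\rho)$.

If $V\in\mathcal O(\epsilon)$, then $\Phi$ satisfies the hypotheses of Lemma 5, by (9). Fix a large integer $R$. Let $T_j$ and $\Lambda_j$ be the operators $q^\Phi_{j\lambda}$ of that lemma for $q=m$ and $q=|\xi|^\gamma$. For $j\in\mathbb Z$, put

$$B_j=\sum_{\substack{k+l=j\\k,l\ne0}}T_ka_k\cdot(\nabla a_l+il\lambda a_l\nabla\Phi).$$

Because $m(k\nabla\Phi)\cdot\nabla\Phi=0$, **no positive power of $\lambda$ occurs in $B_j$**. Consider the system

$$\begin{aligned}
D\psi+Tz\cdot\nabla\phi&=-Tz\cdot\nabla\psi,\\
Dz+Tz\cdot g&=-Tz\cdot\nabla z-B_0-\tilde\nu\Lambda^\gamma z,\\
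Da_j+\big(m(j\nabla\phi)\cdot g\big)a_j&=-\big(T_ja_j-m(j\nabla\phi)a_j\big)\cdot g-T_ja_j\cdot\nabla z\\
&\qquad-Tz\cdot\nabla a_j-B_j-\tilde\nu\Lambda_ja_j .
\end{aligned}$$

Write it as $\mathcal LV=\mathcal F(V)$, and let $(e_\psi,e_z,(e_j))=\mathcal LV-\mathcal F(V)$. Substituting (12) and using Lemma 5, we find for $V\in\mathcal O(\epsilon)$ that

$$Dw+Tw\cdot g+Tw\cdot\nabla w+\tilde\nu\Lambda^\gamma w=e_z+\sum_{j\ne0}(e_j+ij\lambda a_je_\psi)e^{ij\lambda\Phi}+\tilde O_{L^2}(\lambda^{1-R}).\tag{13}$$

The operator $\mathcal L$ is triangular: we solve first for $z$, then for $\psi$, and separately for each $a_j$. By Step 2, its inverse with zero data at $s=-K$ maps $\mathcal O(\rho)$ to $\mathcal O(\rho)$.

The map $\mathcal F$ preserves the support and reality conditions, and $\mathcal F(0)=0$. Moreover,

$$V,V'\in\mathcal O(\epsilon),\quad V-V'\in\mathcal O(\rho)\quad\Longrightarrow\quad\mathcal F(V)-\mathcal F(V')\in\mathcal O(\epsilon\rho).\tag{14}$$

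To see this, note that the classes $\mathcal O_\alpha(\rho)$ are stable under $\nabla$, $T$, $\Lambda^\gamma$ and multiplication by $g$. Under products, the sizes $\rho$ multiply and the exponents $\alpha$ add. The coefficients of $T_j$ and $\lambda^{-\gamma}\Lambda_j$ are smooth functions of finitely many derivatives of $\Phi$. Also,

$$T_ja_j-m(j\nabla\phi)a_j=\big(m(j\nabla\phi+j\nabla\psi)-m(j\nabla\phi)\big)a_j+\text{terms with a factor }\lambda^{-1}.$$

Thus every term of $\mathcal F$ either vanishes to second order at $V=0$, or carries one of the factors $\lambda^{-1}$, $\tilde\nu$, $\tilde\nu\lambda^\gamma$, each of which is at most $C\epsilon$. This gives the factor $\epsilon$ in (14).

For the time weights, every term in the first two equations contains a factor $z$ or two amplitudes $a_k,a_l$. Every term in the third contains an amplitude. This proves (14).

Let $V^0$ be given by $\psi=z=0$ and $a_j=\eta c_jA/(2ij)$ for $1\le j\le J$, with $a_{-j}=\bar a_j$ and all other amplitudes zero. Then $\mathcal LV^0=0$ and $V^0\in\mathcal O(\eta)$. For $0\le k<R$, put

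$$V^{k+1}=V^0+\mathcal L^{-1}\mathcal F(V^k).$$

Only harmonics with $|j|\le2^RJ$ occur in these iterates. By (14), $V^{k+1}-V^k\in\mathcal O(\eta\epsilon^{k+1})$. Hence $V=V^R$ satisfies

$$V-V^0\in\mathcal O(\eta\epsilon),\qquad\mathcal LV-\mathcal F(V)=\mathcal F(V^{R-1})-\mathcal F(V^R)\in\mathcal O(\epsilon^R).\tag{15}$$

Choose $R$ so that $L\epsilon^{R-1}\le L^{-M-1}$. Then (13) is $\tilde O(L^{-M-1})$ in $L^2$.

**Step 4. Conclusion.** The function $\partial_s^l\nabla^k(w-z)$ is a finite sum of oscillations. Their amplitudes are supported in $\mathcal T_1$. They are $\tilde O(\eta e^{\mu s}\lambda^k(\lambda\Omega)^l)$, together with all their spatial derivatives. Lemma 5, and Sobolev embedding for $z$ and $Tz$, give the second bound in (5) with an extra factor $e^{\mu s}$. The first bound in (5) follows from (11) and (15).

Apply Lemma 5 at leading order to the symbol $i\,m(\xi)\otimes\xi$. With (15), we obtain

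$$\begin{aligned}
\nabla w&=\eta\lambda\big[\operatorname{Re}\big(AP(\lambda\Phi)\big)\nabla\phi+\tilde O(\epsilon)\big],\\
\nabla Tw&=\eta\lambda\big[\operatorname{Re}\big(AP(\lambda\Phi)\,m(\nabla\phi)\big)\otimes\nabla\phi+\tilde O(\epsilon)\big].
\end{aligned}$$

Put $H=\chi P(\lambda\Phi)$. It is admissible because $\Phi(0,0)=0$, and it satisfies $|\nabla H|\le C\lambda$. Now (7) follows from (9) and (11).

For (6), first note that $(D+Tw\cdot\nabla)\chi=Tw\cdot\nabla\chi=\tilde O(\eta)$. Next, on $\mathcal T_1$,

$$\lambda(D+Tw\cdot\nabla)\Phi=\lambda e_\psi+\lambda\,T(w-z)\cdot\nabla\Phi=\tilde O(\epsilon).$$

Indeed, the leading part of $T(w-z)$ is orthogonal to $\nabla\Phi$, and the rest is $\tilde O(\eta/\lambda)$.

Finally, replace $w$ by $\zeta(s+K)w$, where $\zeta$ is a fixed smooth function with values in $[0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. The residual is multiplied by $\zeta$ and acquires the terms $\zeta'w+(\zeta^2-\zeta)Tw\cdot\nabla w$. Where $\zeta\ne1$ we have $e^{\mu s}\le Ce^{-3K/4}$, which is negligible. So (4)–(7) hold. ∎

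## 4. The inductive step

For functions on $(-\infty,0]\times\mathbb X$, put

$$\|\theta\|_*=\sup_{t\le0}\big(\|\theta\|_{L^2}+\|\theta\|_{W^{1,\infty}}+\|T\theta\|_{W^{1,\infty}}\big).$$

We need a smoothing kernel that looks only into the past. By [St, Ch. VI, §3.2], there is a continuous, rapidly decreasing function $\psi_0$ on $[1,\infty)$ with integral $1$ and all higher moments zero. Take $\varphi\in C_c^\infty(1,2)$ with integral $1$, and set

$$k_0(\tau)=\int_1^\infty\psi_0(r)\varphi(\tau/r)\,\frac{dr}r .$$

Then $k_0$ is a Schwartz function supported in $[1,\infty)$, with integral $1$ and all higher moments zero. Let $\mathsf k(\tau,x)=k_0(\tau)k_0(x_1)\cdots k_0(x_d)$.

Fix constants $C_{l,\alpha}\ge2\|\partial_\tau^l\partial_x^\alpha\mathsf k\|_{L^1}$, independent of $L$. We also take them large enough for the explicit initial state in Section 5.

**Definition.** A *state of level $L$* is a real $\theta\in C^\infty((-\infty,0];H^\infty)$ with the following two properties, where $u=T\theta$.

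**(S1)** For all $l$ and $\alpha$,

$$\|\partial_t^l\partial_x^\alpha\theta\|_*\le C_{l,\alpha}\,G(\log L)\,L^{El+|\alpha|}.$$

**(S2)** On $[-K/G,0]\times\mathbb X$ there is an admissible $H$ with $|\nabla H|\le L$ and

$$|\partial_tH+u\cdot\nabla H|+|\nabla\theta-G\operatorname{Re}(H)\,n|+\big|\nabla u-G\operatorname{Re}\big(Hm(n)\big)\otimes n\big|\le\epsilon^{1/4}G .$$

Let $L'=L^b$, and let $\epsilon',K',G'$ be the corresponding parameters. The two waves added at this stage have frequencies $N_i$ and envelope sizes $r_i$, where

$$r_1=\epsilon/L,\qquad N_1=L/\epsilon^2,\qquad r_2=\epsilon/N_1,\qquad N_2=\epsilon L' .$$

The definition of $\sigma$ and (3) give

$$G'=N_2^{1-\beta},\qquad G\le N_1^{1-\beta},\qquad G\le\epsilon G',\qquad N_1\le\epsilon N_2,\qquad N_i^\gamma\le\epsilon G.\tag{16}$$

**Proposition 7.** *For every $M$ there is $L_*(M)$ with the following property. If $\theta$ is a state of level $L\ge L_*(M)$, then there is a state $\theta'=\theta+\tilde w_1+\tilde w_2$ of level $L'$ such that $\tilde w_i=0$ for $t\le-K/G$, and*

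$$\sup_{t\le0}\|\mathcal N(\theta')-\mathcal N(\theta)\|_{L^2}\le L^{-M},\tag{17}$$

$$|\tilde w_i|\le CN_i^{-\beta},\qquad|\nabla\tilde w_i|\le CN_i^{1-\beta},\tag{18}$$

$$n\cdot\nabla\theta'(0,x)\ge\tfrac13N_2^{1-\beta}\quad\text{for }|x|\le c/N_2.\tag{19}$$

*Proof.* Given a background $\bar\theta$ and a length $r$, use the variables $s=Gt$ and $y=x/r$, and set

$$U=\frac{T\bar\theta}{Gr},\qquad g=\frac{\nabla_x\bar\theta}G,\qquad\tilde\nu=\frac{\nu}{Gr^\gamma}.$$

Adding $Gr\,w(Gt,x/r)$ to $\bar\theta$ changes $\mathcal N$ by $G^2r$ times the expression in (4). We apply Proposition 6 twice, with accuracy $M+3$, and extend both waves by zero to $t<-K/G$.

**The steering wave.** Take

$$\bar\theta=\theta,\qquad r=r_1,\qquad\lambda=N_1r_1=\epsilon^{-1},\qquad\eta=c_*\epsilon .$$

By (16), $\tilde\nu\lambda^\gamma\le\nu\epsilon$. We check the hypotheses for Model I.

- (A1) holds with $\Omega=L^E$, by (S1), since $r_1L=\epsilon$ and $r_1^{-1}\le L^2$.
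- (A2) follows from (S2), with $h=\operatorname{Re}H$ and $v=\operatorname{Re}(Hm(n))\perp n$.
- Along the trajectory ending at the origin, $H=1+\tilde O(\epsilon^{1/4})$. Since $\operatorname{Re}m(n)=0$, this gives (A3).

Call the resulting wave and admissible function, in the original variables, $w_1$ and $H_1$.

**The main wave.** Take

$$\bar\theta=\theta+w_1,\qquad r=r_2,\qquad\lambda=N_2r_2=L^{b-1-4\delta},\qquad\eta=\frac{G'}{G\lambda}=L^{4\delta-(1-\sigma)(b-1)} .$$

By (3) and (16), we have $\eta\le\epsilon$, $\epsilon^{-1}\le\lambda\le L$ and $\tilde\nu\lambda^\gamma\le\nu\epsilon$. We check the hypotheses for Model II.

- (A1) holds with $\Omega=L^{E+1}$, by (S1) and (5) for $w_1$, since $r_2N_1=\epsilon$ and $r_2^{-1}\le L^2$.
- (A2) holds with the same $h$ and $v$. Indeed, (7) gives $|\nabla w_1|+|\nabla Tw_1|\le G(Ce^s+\tilde O(\epsilon^{1/4}))$. The material derivative of $H$ changes only by $|Tw_1\cdot\nabla H|\lesssim GL/N_1=\epsilon^2G$.
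- Consider the trajectory of $u+Tw_1$ ending at the origin. By the last bound and (6), both $H$ and $H_1$ equal $1+\tilde O(\epsilon^{1/4})$ on it. Adding (S2) and (7) for $w_1$, in which $A_*=e^{\varpi s}$, $\xi_*=p$ and $\eta\lambda=c_*$, gives (A3).

Call the results $w_2$ and $H_2$. By (4), (5), (7) and (16),

$$\sup_t\|\mathcal N(\theta+w_1+w_2)-\mathcal N(\theta)\|_{L^2}\le2L^{-M-1},\qquad\|w_i\|_*\le CG',\tag{20}$$

and the $w_i$ satisfy (18).

**The new geometry.** For $-K'/G'\le t\le0$ we have $|s|\le K'G/G'\lesssim\epsilon$. Hence, in Model II, $A_*=1+\tilde O(\epsilon)$ and $\xi_*=n+\tilde O(\epsilon)$. By (7),

$$\nabla w_2=G'\big[\operatorname{Re}(H_2)\,n+\tilde O(\epsilon)\big],\qquad\nabla Tw_2=G'\big[\operatorname{Re}\big(H_2m(n)\big)\otimes n+\tilde O(\epsilon)\big].$$

The gradients of $\theta+w_1$ and of its velocity are $\tilde O(G)=\tilde O(\epsilon G')$. By (6),

$$|\nabla H_2|\le CN_2\le L',\qquad\big|\big(\partial_t+T(\theta+w_1+w_2)\cdot\nabla\big)H_2\big|\lesssim\epsilon G .$$

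So $\theta+w_1+w_2$ satisfies (S2) at level $L'$, with the function $H_2$ and with error $\tilde O(\epsilon G')$. This is much smaller than the permitted error $\epsilon'^{1/4}G'\ge\epsilon^{1/2}G'$.

**Smoothing.** Put

$$\tilde w_i(t,x)=\iint\mathsf k(\tau,x')\,w_i\big(t-\tau L'^{-E},\,x-x'/L'\big)\,d\tau\,dx' .$$

This is defined for $t\le0$ and vanishes for $t\le-K/G$. It inherits (18) from $w_i$. By (5),

$$\|\partial_t^l\nabla^kw_i\|_{L^2}\lesssim N_2^kL^{(E+3)l}.$$

On the other hand, $L'=N_2/\epsilon$ and $L'^E=L^{E+4}$. By Taylor's formula and the vanishing moments of $\mathsf k$, the difference $\tilde w_i-w_i$ is negligible in $C^1_tH^k_x$ for every $k$.

Therefore (20) gives (17), and (S2) holds for $\theta'$. Since $\operatorname{Re}H_2(0,x)\ge\frac12$ for $|x|\le c/N_2$, we also get (19).

It remains to check (S1). Putting all derivatives on the kernel and using (20), we get

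$$\|\partial_t^l\partial_x^\alpha(\tilde w_1+\tilde w_2)\|_*\le\tfrac12C_{l,\alpha}L'^{\,El+|\alpha|}\,\|w_1+w_2\|_*\le\tfrac12C_{l,\alpha}G'(\log L')L'^{\,El+|\alpha|}.$$

The old state $\theta$ obeys the same bound, because $2G\le G'$. Neither inequality requires a lower bound on $L$ that depends on $l$ or $\alpha$. So (S1) holds for $\theta'$ at all orders, with unchanged constants. ∎

## 5. Proof of Theorem 1

**The initial state.** Let $L=L_0$ be large, and choose $\ell\in\mathbb Z^d$ with $|\ell-\sqrt L\,n|\le\sqrt d$. Let $\rho=1$ on $\mathbb T^d$, and $\rho=e^{-|x|^2}$ on $\mathbb R^d$. Let $\zeta_0$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,0]$. Put

$$\theta_0=\zeta_0\Big(\frac{Gt}K\Big)\frac{G\rho(x)}{|\ell|}\sum_{j=1}^J\frac{c_j}j\,e^{-\nu(j|\ell|)^\gamma t}\sin(j\ell\cdot x),\qquad H=\rho(x)P(\ell\cdot x).$$

On the support of $\theta_0$, the exponential factors equal $1+\tilde O(\epsilon)$. Moreover,

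$$\|\partial_t^l\partial_x^\alpha\theta_0\|_*\le C'_{l,\alpha}G^{1+l}L^{|\alpha|},$$

with constants independent of $L$. We take $C_{l,\alpha}\ge C'_{l,\alpha}$, so that (S1) holds.

For $j\ge1$ we have $|m(j\ell+\xi)-m(\ell)|\le C|\xi|/|\ell|$. It follows that

$$T(\rho e^{ij\ell\cdot x})=\big(m(\ell)\rho+O(|\ell|^{-1})\big)e^{ij\ell\cdot x},$$

and likewise with $\nabla\rho$ in place of $\rho$. Also $m(\ell)\cdot\ell=0$, $\ell/|\ell|=n+O(L^{-1/2})$ and $L^{-1/2}\le\epsilon$. So (S2) holds, with error $\tilde O(\epsilon G)$.

On $\mathbb T^d$, we have $\mathcal N(\theta_0)=0$ exactly for $t\ge t_0:=-K/G$.

**Iteration.** Fix an integer $M_0\ge1$ and take $L_0\ge L_*(M_0)$ large. Put $L_{j+1}=L_j^b$, with corresponding parameters $\epsilon_j,K_j,G_j$. Let

$$M_j=\max\{M\in\mathbb N:\ M\le M_0+j,\ L_*(M)\le L_j\}.$$

Then $M_j\ge M_0$ and $M_j\to\infty$. Apply Proposition 7 with accuracy $M_j$ to pass from the state $\theta_j$ to the state $\theta_{j+1}$.

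For $L_0$ large, the numbers $K_j/G_j$ are less than $\frac12$ and decrease to $0$. Thus every $\theta_j$ vanishes for $t\le-1$. On each interval $(-\infty,t_1]$ with $t_1<0$, the sequence is eventually constant. Its limit $\theta$ therefore belongs to $C^\infty((-\infty,0);H^\infty)$, and for $t<0$,

$$\mathcal N(\theta)=f:=\mathcal N(\theta_0)+\sum_{j\ge0}f_j,\qquad f_j=\mathcal N(\theta_{j+1})-\mathcal N(\theta_j).$$

**Smoothness of the force.** By (S1), for all $k,l$ there is $Q=Q(k,l)$, independent of $j$, $L_0$ and $M_0$, such that

$$\sup_{t\le0}\|\partial_t^lf_j\|_{H^k}\le QL_j^{Q}.$$

By (17), $\sup_t\|f_j\|_{L^2}\le L_j^{-M_j}$. We use the Landau–Kolmogorov inequality on $(-\infty,0]$ and Sobolev interpolation:

$$\|\partial_t^lf_j\|_{L^\infty L^2}\le C_l\|f_j\|_{L^\infty L^2}^{1/2}\|\partial_t^{2l}f_j\|_{L^\infty L^2}^{1/2},\qquad\|F\|_{H^k}\le\|F\|_{L^2}^{1/2}\|F\|_{H^{2k}}^{1/2}.$$

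They give, with a new constant $Q'=Q'(k,l)$,

$$\sup_{t\le0}\|\partial_t^lf_j\|_{H^k}\le Q'L_j^{Q'-M_j/4}.$$

This is summable in $j$, because $M_j\to\infty$. Hence $f\in C^\infty([-1,0];H^\infty)$.

Taking $M_0$ and $L_0$ large makes $\sum_jf_j$ as small as we like in any prescribed $C^k$ norm. Since $\theta(t_0)=\theta_0(t_0)$, this proves the last assertion of the theorem.

**The Hölder bound.** Let $N_{1,j}$ and $N_{2,j}$ be the frequencies used at step $j$. In the sequence

$$N_{1,0}<N_{2,0}<N_{1,1}<N_{2,1}<\cdots$$

consecutive ratios are at least $2$. By (18), $\theta_j\to\theta$ uniformly up to $t=0$. This defines $\theta(0)$, and $\theta(t)\to\theta(0)$ uniformly as $t\uparrow0$. Summing over all frequencies $N$ in the sequence,

$$|(\theta-\theta_0)(t,x)-(\theta-\theta_0)(t,x')|\le C\sum_N\min\big(N^{-\beta},\,N^{1-\beta}|x-x'|\big)\le C|x-x'|^\beta .$$

So $\theta$ is bounded in $C^\beta$.

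**The singularity.** Let $x_j=c\,n/N_{2,j}$, with $c$ as in (19). Then

$$\theta_{j+1}(0,x_j)-\theta_{j+1}(0,0)\ge\tfrac c3N_{2,j}^{-\beta}.$$

All later frequencies are at least $L_{j+1}=N_{2,j}/\epsilon_j$. By (18),

$$|\theta-\theta_{j+1}|\le C\epsilon_j^\beta N_{2,j}^{-\beta}.$$

Thus $\theta(0,x_j)-\theta(0,0)\ge c'|x_j|^\beta$ for some $c'>0$ and all large $j$. Hence $\theta(0)\notin C^{\beta'}$ for any $\beta'>\beta$.

Hölder norms are lower semicontinuous under uniform convergence, so $\|\theta(t)\|_{C^{\beta'}}\to\infty$ as $t\uparrow0$. Since $\theta$ is bounded, it follows that $\|\nabla\theta(t)\|_{L^\infty}\to\infty$. ∎
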